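\documentclass{amsart}
\usepackage{amssymb,hyperref}
\newcommand{\on}{\operatorname}
\newcommand{\Bun}{\on{Bun}}\newcommand{\Gr}{\on{Gr}}\newcommand{\Kos}{\on{Kos}}
\newcommand{\coeff}{\on{coeff}}\newcommand{\loc}{\mathrm{loc}}\newcommand{\Av}{\on{Av}}
\newcommand{\Ad}{\on{Ad}}\newcommand{\gr}{\on{gr}}\newcommand{\Res}{\on{Res}}
\newcommand{\SSp}{\on{SS}}\newcommand{\D}{\on{DMod}}\newcommand{\ad}{\mathrm{ad}}
\newcommand{\cF}{\mathcal F}\newcommand{\cO}{\mathcal O}\newcommand{\cP}{\mathcal P}
\newcommand{\cA}{\mathcal A}\newcommand{\cD}{\mathcal D}\newcommand{\cK}{\mathcal K}
\newcommand{\cT}{\mathcal T}\newcommand{\cE}{\mathcal E}\newcommand{\bF}{\mathbb F}
\newcommand{\fg}{\mathfrak g}\newcommand{\fb}{\mathfrak b}\newcommand{\fn}{\mathfrak n}
\newcommand{\ft}{\mathfrak t}\newcommand{\fh}{\mathfrak h}\newcommand{\fc}{\mathfrak c}
\newcommand{\dd}{\mathbf d}\newcommand{\sm}{\mathsf m}\newcommand{\wh}{\widehat}
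\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{pr}[subsubsection]{Proposition}
\newtheorem{lm}[subsubsection]{Lemma}
\theoremstyle{remark}\newtheorem{rem}[subsubsection]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Quantum geometric Whittaker coefficients at all levels}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every non-zero cuspidal twisted D-module on $\Bun_G$ has a non-zero Whittaker coefficient, for any connected reductive group and any level. We assume nothing about holonomicity or singular support, and we use no spectral action. We also show that a twisted D-module has all its Whittaker coefficients equal to zero if and only if its singular support is irregular, if and only if it is Whittaker-anti-tempered.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction.}

\subsubsection{} A cusp form on the upper half plane is determined by its Fourier coefficients. On a general reductive group, a non-zero cusp form may have all its Whittaker coefficients equal to zero \cite{HPS}. F{\ae}rgeman and Raskin \cite{FR} showed that this does not happen for cuspidal D-modules on $\Bun_G$. We prove the same for the categories $\D_\kappa(\Bun_G)$ of twisted D-modules that appear in quantum geometric Langlands theory.

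\subsection{Earlier work.}
The argument of \cite{FR} concerns the critical level. It uses the spectral action to reduce to sheaves with nilpotent singular support.

Bogdanova \cite{Bo1} proved non-vanishing for adjoint $G$ and rational $\kappa$, for ind-regular-holonomic objects with nilpotent singular support. She deduced the case of general twisted D-modules from the conjectural metaplectic spectral action of \cite{GL}. In \cite{Bo2} she treats nilpotent sheaves for non-adjoint groups. Park \cite{Pa} has constructed the metaplectic spectral action in the Betti setting; as far as we know, the de Rham conjecture is open.

For simple $G$ and irrational $\kappa$, non-vanishing is part of the preprint \cite{OAI}, which proceeds by deformation from the ordinary geometric Langlands equivalence. For Betti automorphic sheaves, Taylor \cite{Ta} showed that anti-temperedness at a point is equivalent to irregularity of the singular support, extending a theorem of \cite{FR}.

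These works leave open the case of general twisted D-modules at rational levels. Our argument treats all levels at once and does not depend on the geometric Langlands equivalence.

\subsection{Main results.}
Let $G$ be a connected reductive group and $\kappa$ any level. Let $\coeff^{\loc}$ be the functor of \cite{Bo1} that assembles the coefficients $\coeff_D$, where $D$ runs over $\check\Lambda^+$-valued divisors.

\begin{thm}\label{A}
If $\cF\in\D_\kappa(\Bun_G)$ is cuspidal and non-zero, then $\coeff^{\loc}(\cF)\neq0$. The same holds for every non-zero $\cF$ that is $*$-extended from an open substack which is quasi-compact on each connected component.
\end{thm}

Cuspidality is only used to locate the singular support, because we determine the kernel exactly. Let $\Kos_D$ be the $D$-Kostant slice of \cite{Bo1}.

\begin{thm}\label{B}
For $\cF\in\D_\kappa(\Bun_G)$, we have $\coeff^{\loc}(\cF)=0$ if and only if $\SSp(\cF)$ meets none of the $\Kos_D$.
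\end{thm}

\begin{thm}\label{C}
For $\cF\in\D_\kappa(\Bun_G)$ and $x\in X$, the following are equivalent:
\begin{enumerate}
\item[(a)] $\coeff_\dd(\cF)=0$ for all Whittaker data $\dd$ (Section \ref{coeffs});
\item[(b)] $\SSp(\cF)$ contains no generically regular Higgs bundle;
\item[(c)] $\cF$ is Whittaker-anti-tempered at $x$.
\end{enumerate}
If $G$ has connected center, they are equivalent to $\coeff^{\loc}(\cF)=0$.
\end{thm}

So for connected center $\coeff^{\loc}$ descends to a conservative functor on the Whittaker-tempered quotient. This makes the conditional theorem of \cite{Bo1} unconditional. For every $G$, Whittaker-temperedness is independent of $x$, as expected there.

\begin{rem}
We do not claim the last sentence of Theorem \ref{C} for disconnected center, and we do not expect it: the coefficients of Lysenko's theta sheaf for $\on{SL}_2$ \cite{Ly} are supported on a single square class. Theorems \ref{A} and \ref{B} need no assumption on the center.
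\end{rem}

\subsection{Outline of the argument.}
\subsubsection{} Bogdanova, following Nadler and Taylor \cite{NT}, chooses $D$ minimal so that $\Kos_D$ meets the singular support in one point, and identifies $\coeff_D$ with a microstalk. For a general D-module the intersection has positive dimension, and microstalks are not available.

We let some points of $D$ move in a family $S$. This gives a map from the Kostant slices to $T^*S$. In Section \ref{kos} we arrange that it is quasi-finite at one point of the singular support. The moving points pin down the characteristic polynomial, and minimality of $D$ does the rest.

\subsubsection{} In Section \ref{micro} we show that one such point forces non-vanishing. We do not identify the coefficient with its microlocalization at that point. We only construct a map from the first to the second, and show that its image generates. Moving points and isolated points of a cotangent correspondence were used in a similar way in \cite[\S20]{AGKRRV}.

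\subsubsection{} Section \ref{temp} relates singular support to local Whittaker averaging, and adapts Beraldo's proof \cite{Be} that cuspidal objects are tempered. Independence of $x$ and the case of disconnected center both rest on the fact that the irregular points of a Higgs field move freely in an involutive family (Proposition \ref{free}).

\subsection{Notations and conventions.}
We work over $k=\mathbb C$, with a smooth connected projective curve $X$. The letter $K$ denotes an algebraically closed extension of $k$.

The symbols $B,B^-,N,T,\check\Lambda,\alpha_i,\check\rho$ have their usual meaning, and $\on{ch}:\fg\to\fc$ is the adjoint quotient. We fix a non-degenerate invariant form $\langle\,,\rangle$ on $\fg$ that is rational and positive definite on $\check\Lambda$, and negative simple root vectors $f_i$ with sum $f$.

A level is any invariant symmetric form on $\fg$. Its twisting is a $k$-linear combination of line bundles. We use left D-modules. We use without comment that a complex of $\cO$-modules or D-modules vanishes if its derived fibers at all field-valued points vanish.

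\section{Generalities.}

\subsection{Higgs bundles and singular support.}
We identify $T^*\Bun_G$ with the stack of Higgs bundles $(\cP,\varphi)$, and write $\cA$ for the Hitchin base.

A \emph{coherent piece} of $\cF\in\D_\kappa(\Bun_G)$ is a coherent submodule $M\subset H^i(\cF)|_U$, where $U$ is a quasi-compact open. We define $\SSp(\cF)$ as the union of the $\SSp(M)$. It is conic. It is stable under specialization, since coherent submodules extend to larger opens. The irreducible components of $\SSp(M)$ are involutive \cite{Ga}.

\subsection{Coefficient functors.}\label{coeffs}
A \emph{Whittaker datum} $\dd$ is a $T$-bundle $\cP_T$ together with non-zero maps $s_i:\alpha_i(\cP_T)\to\omega$. We also consider data over fields $K$ and in families. A datum is \emph{non-degenerate at $x$} if no $s_i$ vanishes at $x$.

Let $\Bun_N^\dd$ be the stack of $B$-bundles inducing $\cP_T$, and let $p$ be its map to $\Bun_G$. The $s_i$ define a function $\psi:\Bun_N^\dd\to H^1(X,\omega)=\mathbb A^1$. The twisting is trivial on $\Bun_N^\dd$, and we put
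\[
\coeff_\dd(\cF)=C_{\mathrm{dR}}(\Bun_N^\dd,\,p^!\cF\otimes\psi^!\exp).
\]
The \emph{Kostant slice} $\Kos_\dd$ classifies $\cP_B\in\Bun_N^\dd$ with a Higgs field $\varphi\equiv\sum s_if_i \bmod\fb$.

For a $\check\Lambda$-valued divisor $D$, we write $\dd(-D)$ for the datum obtained by twisting $\cP_T$, provided that the $s_i$ remain regular. Fix $\omega^{1/2}$. The standard datum $\check\rho(\omega)$ then gives $\coeff_D$ and $\Kos_D$ for $\check\Lambda^+$-valued $D$.

The $\coeff_D(\cF)$ are the fibers of $\coeff^{\loc}(\cF)$ along the relevant orbits \cite[\S2.2]{Bo1}. Thus $\coeff^{\loc}(\cF)=0$ means that $\coeff_D(\cF)=0$ for all $D$ over all $K$. Field extensions are needed already for $G=\mathbb G_m$.

\subsection{Generic form of a Higgs bundle.}\label{generic}
Put $\bF=K(X)$. Fix a rational $1$-form $\eta$ that is the square of a rational section of $\omega^{1/2}$. For $a\in\cA(K)$, let $\gamma_a\in(f+\fb)(\bF)\,\eta$ be the element of Kostant's section with characteristic polynomial $a$.

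Let $c\in T_{\ad}(\bF)$, and write $\Ad_cf_i=c_if_i$. Kostant's theorem says that, wherever $\eta$ and the $c_i$ are units, every element of $\Ad_c(f+\fb)\eta$ is conjugate to some $\Ad_c\gamma_a$ by a unique element of $N$.

The centralizer $J$ of $\gamma_a$ is commutative, and $J/Z_G$ is connected. So $\Gamma_a=\pi_0(J)$ is a quotient of $\Gamma=\pi_0(Z_G)\cong\on{coker}(\check\Lambda\to\check\Lambda_{\ad})$. By Steinberg's theorem, torsors under connected linear groups over $\bF$ are trivial. Hence a generically regular $\varphi$ with characteristic polynomial $a$ is determined over $\bF$ by the class
\[
[\varphi]\in H^1(\bF,\Gamma_a)
\]
induced from the $J$-torsor $\on{Isom}(\gamma_a,\varphi)$. This class is unramified at every point where $\varphi$ is regular.

The class of $\Ad_c\gamma_a$ is the image of $c$ under the surjection $T_{\ad}(\bF)\to H^1(\bF,\Gamma_a)$. Generic $B$-reductions extend over $X$. Therefore every generically regular Higgs bundle lies in some $\Kos_\dd$, and it lies in some $\Kos_D$ exactly when $[\varphi]$ is trivial.

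\section{Whittaker-temperedness.}\label{temp}

\subsection{Local formalism.}
Fix distinct points $x_1,\dots,x_m$ and dominant coweights $\varpi_1,\dots,\varpi_m$ of $G_{\ad}$. In this section $LG$, $L^+G$ and $\Gr$ denote products over these points.

Let $\cK_\varpi\subset I_\varpi$ be the conjugates by $t^{-\check\rho-\varpi}$ of the first congruence subgroup and of the pro-unipotent radical of the Iwahori subgroup. Let $\chi$ be a non-degenerate character of $I_\varpi/\cK_\varpi=N^m$. It is trivial on $I_\varpi\cap L^+G$.

Let $\Av_\varpi(\cF)$ be the $*$-average with respect to $(I_\varpi,\chi)$ of the pullback of $\cF$ to the stack of bundles with full level structure. We call $\cF$ \emph{Whittaker-anti-tempered at $x$} if $\Av_\varpi(\cF)=0$ for $m=1$, $x_1=x$, $\varpi=0$. By \cite{Ra}, this is equivalent to the vanishing of the full Whittaker average; see \cite[\S4.2]{FR} and \cite[\S3.1]{Bo1}.

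\subsection{Whittaker averaging and singular support.}
The following is proved in \cite{FR,Bo1} for regular holonomic objects.

\begin{lm}\label{finite}
Let $G$ act on a smooth stack with an equivariant twisting. Let $\cF$ be a complex of twisted D-modules that is $B^-$-equivariant against a character. If the moment map sends $\SSp(\cF)$ to irregular elements, then $\Av_*^{N,\chi}(\cF)=0$.
\end{lm}

\begin{proof}
Pull back along the action map from $G\times Y_0$, where $Y_0$ is a smooth affine chart. We get a twisted D-module $M$ on $\mathcal B\times Y_0$, with $\mathcal B=B^-\backslash G$. The functor has finite amplitude and commutes with colimits. So we may assume that $M$ is a coherent module and is pure, meaning that all its non-zero submodules have singular support of the same codimension $r$. Let $M(-j)$ be its twist by the $(-j)$-th power of an ample line bundle on $\mathcal B$.

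We first show that $\Gamma(M(-j))=0$ for $j\gg0$. The module $M$ embeds in $\mathcal Ext^r(M',\cD)$, where $M'=\mathcal Ext^r(M,\cD)$. The latter has a good filtration whose associated graded embeds in $\mathcal Ext^r(\gr M',\cO)$. So $M$ has a good filtration such that $\gr M$ has no embedded components; see \cite[A:IV]{Bj}.

The irregular locus of $T^*\mathcal B$ is a union of divisors, one for each simple root, whose characteristic leaves are projective lines. By involutivity, every component $C$ of $\SSp(M)$ is a union of such lines. Now $\gr M$ is an iterated extension of torsion-free sheaves on the $C$. Each of these embeds in a sum of copies of some $\cO_C(j_0)$, and $\cO_C(j_0-j)$ has no sections for $j>j_0$. This proves the claim.

Twisting does not change the D-module on $G\times Y_0$. Also, D-modules supported off the open $N$-orbit of $\mathcal B$ have no $(\fn,\chi)$-homology. So, with a normalization independent of $j$,
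\begin{equation}\label{hom}
\Av_*^{N,\chi}(M)\cong C_\bullet\bigl(\fn,\ \cO(G)\otimes R\Gamma(M(-j))\otimes\chi\bigr),
\end{equation}
where $\fn$ acts at $g\in G$ through $\Ad_g^{-1}$. As $N$ is affine, the left side lies in degrees $\le0$.

For a $\fg$-module $V$, the space $\cO(G)\otimes V$ is a $G$-equivariant $U(\fg)$-module. Such modules have no higher $(\fn,\chi)$-homology. Indeed, for a finitely generated one, the Kazhdan filtration reduces this to the Tor-independence of $f+\fb$ and a $G$-equivariant sheaf on $\fg$, which holds because $G\times(f+\fb)\to\fg$ is smooth (compare \cite{Ko,GG}). So for $j\gg0$ the right side of (\ref{hom}) lies in degrees $\ge1$. Hence both sides vanish.
\end{proof}

\begin{pr}\label{localform}
If $\Av_\varpi(\cF)\ne0$, then $\SSp(\cF)$ contains a Higgs bundle that is conjugate, on the punctured disc at each $x_l$, to an element of
\[
\Bigl(\sum\nolimits_i t^{\langle\alpha_i,\varpi_l\rangle}f_i+\fb((t))\Bigr)dt .
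\]
In particular, this Higgs bundle is generically regular.
\end{pr}

\begin{proof}
Put $\cF_1=\Av_*^{\cK_\varpi}(\cF)$. It lives on the stack of bundles with $\cK_\varpi$-level structure, on which $G^m$ acts. It is $(B^-)^m$-equivariant against a character, and $\Av_\varpi(\cF)=\Av_*^{N^m,\chi}(\cF_1)$. By Lemma \ref{finite} for $G^m$, some Higgs field in $\SSp(\cF_1)$ has regular residue at every $x_l$. By Kostant's theorem, it is conjugate there into $\Ad_{t^{-\check\rho-\varpi_l}}(f+\fb[[t]])\,dt/t$, which has the stated form.

It remains to see that this Higgs field agrees, away from the $x_l$, with one in $\SSp(\cF)$. This is the usual estimate for Hecke functors (\cite{NY}, \cite[\S4.4]{FR}), and it holds for all D-modules. Indeed, choose an equivariant smooth compactification of the orbit $\cK_\varpi\cdot1\subset\Gr$ that maps to $\Gr$. Then $\cF_1$ is a proper direct image of an object that is locally the external product of $\cF$ with a fixed kernel. Covectors of the kernel vanish on the tangent vectors given by regluing at any other point of $X$. So the two Higgs fields agree near that point.
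\end{proof}

\subsection{Cuspidal objects.}
An object $\cF$ is \emph{cuspidal} if its $*$-constant terms for all proper parabolics vanish. Then $\cF=j_*j^*\cF$ for an open $j:U\to\Bun_G$ that is quasi-compact on each component.

The proof of this in \cite[\S1.4]{DG2} applies to any twisting. Outside such a $U$, every bundle is induced from a bundle $\cP_M$ for a proper Levi subgroup with $H^1(X,(\fn_P)_{\cP_M})=0$. The $!$-fiber of $\cF$ there is then a shift of a $!$-fiber of the constant term.

\begin{pr}\label{cusp}
If $\cF=j_*\cF_U$ is non-zero, with $U$ as above, then $\Av_\varpi(\cF)\neq0$ for all choices of the $x_l$ and $\varpi_l$.
\end{pr}

\begin{proof}
The use of infinitely connective kernels and of affineness is due to Beraldo \cite{Be}.

We have $\Av_\varpi(\cF)=\mathcal W*\cF$, where $\mathcal W$ is the $*$-extension to $\Gr$ of the exponential on $I_\varpi\cdot1$. Suppose that $\mathcal W*\cF=0$. Put $A'=\Av_*^{L^+G}(\mathcal W)$. This is a bounded holonomic object of the twisted spherical category, and $A'*\cF=0$. It is non-zero, because $R\mathrm{Hom}(\delta_1,A')$ is the $!$-fiber of $\mathcal W$ at $1$.

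Shift $A'$ so that its top cohomology $V$ is in degree $0$. Let $V^\vee$ be the Verdier dual of the pullback of $V$ under inversion, and put $A=V^\vee*A'$. Convolution of spherical objects is t-exact by semismallness. So $A$ lies in degrees $\le0$, and evaluation gives a surjection from $H^0(A)=V^\vee*V$ to $\delta_1$.

Thus $C=\on{Cone}(A\to\delta_1)$ lies in degrees $\le-1$, and $C^{*n}$ lies in degrees $\le-n$. Since $A*\cF=0$, we get $\cF\cong\on{colim}_nC^{*n}*\cF$. All these kernels are supported on the neutral component of $\Gr$, so we may assume that $U$ is quasi-compact.

Fix a field-valued point of $\Bun_G$, and let $\pi:\Gr\to\Bun_G$ be the corresponding modification map. On each Schubert variety $\pi$ is an affine morphism, since its fibers classify isomorphisms of bundles with bounded poles. So $\pi_*$ is right t-exact. Let $C_n$ be the pullback of $C^{*n}$ under inversion. Then $\on{colim}_n\pi_*C_n=0$.

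By base change and the projection formula, the $!$-fiber of $C^{*n}*\cF$ at our point is the renormalized de Rham cohomology of $U$ with coefficients in $\pi_*C_n\otimes^!\cF_U$. This functor is continuous \cite[\S9]{DG1}. So all $!$-fibers of $\cF$ vanish, a contradiction.
\end{proof}

\section{Generalized Kostant slices.}\label{kos}

\subsection{Slices and affine Springer fibers.}
Let $X^\circ$ be $X$ or $X\setminus\{x\}$. Let $\dd_0$ be a datum over $k$ that is non-degenerate outside $X^\circ$. Let $\mathsf K$ be the disjoint union of the $\Kos_{\dd_0(-D)}$, for $D$ supported on $X^\circ$.

Trivialize $\cP_T$ generically, so that $s_i=c_i\eta$. We choose this trivialization and $\eta$ to be regular and invertible outside $X^\circ$. Put $\gamma(a)=\Ad_c\gamma_a$.

By Kostant's theorem, a point of $\mathsf K$ is the same as a pair $(a,(g_y)_{y\in X})$ such that:
\begin{itemize}
\item $g_y\in\Gr_y$, with $g_y=1$ for almost all $y$ and for $y\notin X^\circ$;
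\item $\Ad_{g_y}^{-1}\gamma(a)$ has no pole at $y$.
\end{itemize}
If $g_y$ lies in the semi-infinite orbit $S^{\lambda_y}=LN\cdot t^{\lambda_y}$, then the $T$-bundle is $\cO(-\sum\lambda_y\,y)$. We call $\sum_y\langle2\rho,\lambda_y\rangle$ the \emph{height} of the point. Heights are bounded below, because the $s_i$ are regular and non-zero.

Call $y\in X^\circ$ \emph{good} if $\eta$, the $c_i$ and the trivialization are regular and invertible at $y$. At such a point choose the formal coordinate $t$ with $dt=\eta$, and put
\[
\sm_y(a,g)=\Res_y\langle\gamma(a),\ \partial_tg\cdot g^{-1}\rangle .
\]
This is unchanged by right multiplication of $g$ by $L^+G$. So it is a regular function on the affine Springer fiber.

\begin{lm}\label{momentum}
Let $y$ be good, and let $(\cP_B,\varphi)\in\mathsf K$ have $g_y\in S^\lambda$.
\begin{enumerate}
\item The coweight $\lambda$ is dominant, and $\sm_y=\langle\lambda,h\rangle$ for some lift $h\in\ft$ of $a(y)$.
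\item Let the point $y$ of the divisor move. Then the tangent vector $\partial/\partial y$ has a lift to the resulting family of stacks $\Bun_N^\dd$ on which $d\psi=0$ and $\varphi=\pm\sm_y$.
\end{enumerate}
\end{lm}

\begin{proof}
Write $g_y=nt^\lambda$ and $\varphi=\Ad_{g_y}^{-1}\gamma(a)$. The $f_i$-component of $\varphi$ is $t^{\langle\alpha_i,\lambda\rangle}c_i\eta$. So $\lambda$ is dominant, and $\varphi(y)$ lies in the parabolic subalgebra attached to $\lambda$.

The Cartan component of $\varphi$ has no pole, so the simple root coordinates of $n$ have none. Hence $\Res\langle\gamma(a),\partial_tn\cdot n^{-1}\rangle=0$ and $\sm_y=\langle\lambda,\varphi(y)\rangle$. This gives (1). For (2), replace $t^\lambda$ by $(t-\epsilon)^\lambda$ and keep $n$ fixed.
\end{proof}

\subsection{An isolated point.}

\begin{pr}\label{isolated}
Suppose that some point of $\mathsf K$ lies over $\SSp(\cF)$. Then there are such a point $z\in\Kos_\dd\subset\mathsf K$ and distinct good points $y_1,\dots,y_m$ with the following property. Let $C\to\Kos_\dd$ be an irreducible curve through $z$ whose generic point lies over $\SSp(\cF)$. If all $\sm_{y_j}$ are constant on $C$, then the map $C\to\Kos_\dd$ is constant.
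\end{pr}

\begin{proof}
\emph{Step 1: the characteristic polynomial.} For $a\in\cA(k)$, choose a finite Galois cover $X'\to X$ over which the semisimple part of $\gamma(a)$ is $\Ad_u(h)\eta$. Here $u$ and $h$ are rational maps to $G$ and $\ft$. Let $T_a\subset T$ be the smallest subtorus whose Lie algebra $\ft_a$ contains the image of $h$, and put $r(a)=\dim T_a$.

At any good point $y$, each lift of $a(y)$ to $\ft$ lies in a rational subspace of dimension at most $r(a)$. For $y'\in X'$ outside a countable set, $\ft_a$ is the smallest rational subspace containing $h(y')$.

Choose $z_0=(a,(g_y))$ over $\SSp(\cF)$ with $r(a)$ maximal. Consider good points $y$, with a point $y'$ above them, such that $y'$ is outside this countable set, $g_y=1$, the cover is \'etale over $y$, and $u,h$ are regular over $y$. For a coweight $\mu$ of $T_a$, let $\cA_{y,\mu}\subset\cA$ be the set of $a'$ such that $a'(y)$ has a lift $h'\in\ft_a$ with $\langle\mu,h'\rangle=\langle\mu,h(y')\rangle$. It is closed, because $\ft\to\fc$ is finite.

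If $a'\ne a$, then $a'(y)\ne a(y)$ for almost all $y$. For such $y$ we have $a'\notin\cA_{y,\mu}$ when $\mu$ is general. By noetherianity there are distinct points $y_j$ and coweights $\mu_j$ with
\begin{equation}\label{cut}
\textstyle\bigcap_j\cA_{y_j,\mu_j}=\{a\}.
\end{equation}

\emph{Step 2: prescribing the $\sm_{y_j}$.} The torus $uT_au^{-1}$ is defined over $k(X)$ and centralizes $\gamma(a)$. Choose rational functions $v_j$ on $X'$ such that $v_j$ has a simple zero at $y'_j$, is a unit at all other points over $y_1,\dots,y_m$, and is equal to $1$ to high order over $X\setminus X^\circ$. Let $b\in G(k(X))$ be the product of the norms of the elements $u\mu_j(v_j)u^{-1}$.

Then $(a,(bg_y))$ is a point of $\mathsf K$ with the same Higgs bundle as $z_0$. As $b$ centralizes $\gamma(a)$, we have
\[
\langle\gamma(a),db\cdot b^{-1}\rangle=\textstyle\sum_j\on{Tr}_{X'/X}\bigl(\langle\mu_j,h\rangle\,\eta\cdot d\log v_j\bigr).
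\]
So at this point $\sm_{y_j}=\langle\mu_j,h(y_j')\rangle$.

Among the points of $\mathsf K$ over $\SSp(\cF)$ with characteristic polynomial $a$ and with these values of the $\sm_{y_j}$, let $z$ be one of minimal height.

\emph{Step 3: the characteristic polynomial is constant on $C$.} Let $a_s$ be the characteristic polynomial at $s\in C$, and fix $j$. After replacing $C$ by a finite cover, we can lift $a_s(y_j)$ to $h_s\in\ft$, with value $h(y_j')$ at $z$.

By maximality of $r(a)$, each $h_s$ lies in a rational subspace of dimension at most $r(a)$. There are countably many such subspaces and $C$ is irreducible, so one of them contains all $h_s$. It contains $h(y'_j)$, so it is $\ft_a$.

By Lemma \ref{momentum}(1) and irreducibility, there is a single coweight $\nu$ with $\langle\nu,h_s\rangle=\langle\mu_j,h(y'_j)\rangle$ for all $s$. Then $\nu-\mu_j$ is orthogonal to $h(y'_j)$, and therefore to $\ft_a$. So $a_s\in\cA_{y_j,\mu_j}$. By (\ref{cut}), $a_s=a$.

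\emph{Step 4: degeneration.} We may assume that $C$ is smooth. It is now described by a map to a finite product of orbits $S^{\lambda_y}$ with $y\in X^\circ$. Suppose that this map is not constant. The orbits are ind-affine and $\Gr$ is ind-projective. So at some point of the completion $\overline C$, the map lands in $\prod S^{\lambda'_y}$ with all $\lambda'_y\le\lambda_y$ and at least one inequality strict.

This limit is a point of $\mathsf K$ over $\SSp(\cF)$, with characteristic polynomial $a$. The $\sm_{y_j}$ are regular on $\overline C$, so they keep their values. Its height is smaller than that of $z$, a contradiction.
\end{proof}

\subsection{Irregular points move freely.}
We use the theorem of Eisenbud and Frenkel \cite{EF} that the jet schemes of the nilpotent cone are irreducible of the expected dimension. Put $O=k[[t]]$ and $n=\dim N$. Degenerating to the zero fiber by scaling, we obtain the following. In every fiber of $\fg(O/t^j)\to\fc(O/t^j)$,
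\begin{equation}\label{jets}
\dim\{\varphi:\varphi(0)\text{ is irregular}\}\le2nj-1 .
\end{equation}

\begin{pr}\label{free}
Let $\Sigma\subset T^*\Bun_G$ be irreducible and involutive, with generically regular generic point. Then the points $y_1,\dots,y_r$ of $X$ at which the generic Higgs field of $\Sigma$ is irregular are algebraically independent over $k$.
\end{pr}

\begin{proof}
\emph{Local estimate.} For a generically regular $\varphi\in\fg(O)$, let $\delta$ be the length of the cokernel of $d\on{ch}_\varphi$. Put $\cT=\ker(d\on{ch}_\varphi)/[\fg(O),\varphi]$. It has length $2\delta$. Indeed, the maximal minors of $d\on{ch}$ are, up to a constant, the Pfaffians of size $2n$ of the Poisson bivector, since the two are proportional and both vanish only in codimension $3$. Writing $\tau=[u,\varphi]$ with $u\in\fg((t))$, we get a symplectic form $(\tau,\tau')=\Res\langle u,\tau'\rangle dt$ on $\cT$.

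Take a smooth irreducible family of such $\varphi$, with $\on{ch}(\varphi)$ and $\delta>0$ fixed. Let $\rho$ be the dimension of the image in $\cT$ of its tangent space at a point. We claim that $\rho\le\delta-1$.

For $j\gg0$, the $G(O)$-saturation of the family has image of dimension at least $2nj-2\delta+\rho$ in $\fg(O/t^j)$. Over each point of this image, the jets modulo $t^{j+\delta}$ with the given characteristic polynomial are cut out by $d\on{ch}_\varphi(\epsilon)\equiv0\bmod t^\delta$. They form an affine space of dimension $2n\delta+\delta$. So (\ref{jets}) gives $2n(j+\delta)-\delta+\rho\le2n(j+\delta)-1$, as claimed.

\emph{Global estimate.} Work in a smooth chart, at a general point $(\cP,\varphi)$ of $\Sigma$. There the $y_l$ are \'etale-locally defined functions, and their multiplicities $\delta_l$ are constant. Let $\Theta=H^1(X,\fg_\cP\to\fg_\cP\otimes\omega)$, with its symplectic form $\Omega$. The image $V\subset\Theta$ of the tangent space of $\Sigma$ is coisotropic. So is the kernel $\Theta_0$ of the differential of the Hitchin map, since Hitchin's Hamiltonians commute. Let $I$ be the image of $V\cap\Theta_0$ in $\bigoplus_l\cT_{y_l}$.

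For $\tau\in\bigoplus\cT_{y_l}$, regluing by the corresponding elements $u$ gives $\theta_\tau\in\Theta_0$ with local class $\tau$. On $\Theta_0$, the functional $\Omega(\theta_\tau,-)$ is, up to sign, the pairing of $\tau$ with the local class.

Let $\tau,\tau'\in I^\perp$. Then $\theta_{\tau'}=v+w$ with $v\in V^\perp\subset V$ and $w\in\Theta_0^\perp\subset\Theta_0$. So $v\in V\cap\Theta_0$, and $\Omega(\theta_\tau,\theta_{\tau'})=0$. Thus $I^\perp$ is isotropic, and $\dim I\ge\sum\delta_l$.

Now apply the local estimate to the fiber of $\Sigma$ on which the characteristic polynomial and all $y_l$ are fixed. This fiber is smooth at our point. We get $\dim I\le\sum(\delta_l-1)+\on{rk}(dy_1,\dots,dy_r)$. So the rank is $r$.
\end{proof}

\subsection{Reaching the standard slices.}

\begin{pr}\label{standard}
Suppose that $\varpi_1,\dots,\varpi_m$ generate $\Gamma$, and that $\SSp(\cF)$ contains a Higgs bundle $\varphi_0$ as in Proposition \ref{localform}. Then $\SSp(\cF)$ meets some $\Kos_D$.
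\end{pr}

\begin{proof}
Choose a coherent piece of $\cF$ and a component of its singular support through $\varphi_0$. Let $\varphi$ be the geometric generic point of this component, with characteristic polynomial $a$ and irregular points $y_1,\dots,y_r$. Let $\epsilon_i\in\Gamma_a$ be the monodromy of $[\varphi]$ at $y_i$. Everything is defined over a finitely generated field $K_0$, which we replace by finite extensions as needed. For a discrete valuation ring $R$ of $K_0/k$, let $\cO_R$ be the local ring of $X_R$ at the generic point of the special fiber.

\emph{The $\epsilon_i$ generate $\Gamma_a$.} Let $\Gamma'$ be the quotient of $\Gamma_a$ by the $\epsilon_i$. The $\Gamma'$-class of $\varphi$ is unramified, so it comes from $H^1(X,\Gamma')$. Choose $R$ along which $\varphi$ specializes to $\varphi_0$. Over $\cO_R$ the centralizer $J$ is smooth, and $\on{Isom}(\gamma_a,\varphi)$ is a $J$-torsor. By smoothness, the homomorphism $J\to\Gamma'$ extends from the generic fiber to $\cO_R$. So the $\Gamma'$-class of $\varphi_0$ is the same unramified class. Its monodromy at $x_l$ is $\varpi_l$, so $\Gamma'=0$.

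\emph{Specializing the class.} If $\Gamma_a=0$, then $[\varphi]$ is trivial. Otherwise, let $\overline T\to T_{\ad}$ be the quotient of $T$ with kernel $\Gamma_a$ over $T_{\ad}$. Lift the $\epsilon_i$ to coweights $\tilde\epsilon_i$ of $T_{\ad}$ with sum zero.

Let $\mathcal H$ be the variety of pairs consisting of $(y_i)\in X^r$ and an isomorphism class of $\overline T$-bundles inducing $\cO(\sum\tilde\epsilon_iy_i)$. It is an $H^1(X,\Gamma_a)$-torsor over $X^r$. It is connected, because the $\epsilon_i$ generate $\Gamma_a$. A point of $\mathcal H$, with a generic trivialization of the $\overline T$-bundle, gives a rational map $c$ to $T_{\ad}$, and hence a $\Gamma_a$-class.

The class $[\varphi]$ arises in this way. By Proposition \ref{free}, it arises from the generic point of $\mathcal H$. Choose $R$ centered at a point of $\mathcal H$ where all $y_i$ coincide and the bundle is trivial. Then $[\varphi]$ is represented by some $c\in T_{\ad}(\cO_R)$ with reduction $1$.

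\emph{Specializing the Higgs bundle.} Generically, $\varphi$ is isomorphic to $\Ad_c\gamma_a$. Since $\SSp(\cF)$ is conic, we may rescale so that $a\in\cA(R)$. Extend the $G$-bundle over $\cO_R$ by means of its generic trivialization. It then extends over the regular surface $X_R$ \cite[Theorem 6.13]{CTS}, and the Higgs field extends by normality. The special fiber lies in $\SSp(\cF)$ and has trivial class.

In both cases $\SSp(\cF)$ meets some $\Kos_D$ over a field extension. By spreading out, it does so over $k$.
\end{proof}

\section{Twisted Whittaker coefficients and microlocalization.}\label{micro}

\subsection{Charts and hyperbolic symmetry.}\label{charts}
Let $\dd$ be a Whittaker datum over a smooth affine variety $S$. We shrink $S$ around a given point when necessary. Let $U\subset\Bun_G$ be a quasi-compact open containing the image of $\Bun_N^\dd$. As in \cite{NT,Bo1}, we rigidify along $\ell x_0$, for a point $x_0\in X$ and $\ell\gg0$.

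Trivialize $\cP_T$ along $\ell x_0$. Let $Y$ and $Z$ be obtained from $U$ and $\Bun_N^\dd$ by adding level structure. Then $Y$ is a smooth quasi-projective variety \cite{Va}. The map $Z\to S$ is an iterated torsor under vector bundles, so $Z$ is affine. The map $Z\to Y\times S$ is a locally closed embedding, because a $B$-reduction is determined by the jets of its Pl\"ucker maps.

Put $H=N(\cO_{x_0}/t^\ell)$ and $d=\dim H$. The group $H$ acts on $Y$ and $Z$, and so does $\mathbb G_m$ through $2\check\rho$. Line bundles on $Z$ come from $S$, so the twisting is equivariantly trivial on $Z$.

Let $\pi:Z\to Y$ be the projection. Let $L$ be the variety of pairs $(z,\xi)$, with $z\in Z$ and $\xi\in T^*_{\pi(z)}Y$, such that $\pi^*\xi-d\psi$ vanishes on $T_{Z/S}$. This covector defines an $H$-invariant map
\[
\sigma:L\to T^*S .
\]
A point of $L$ over $s\in S$ is given by the same data as a point of $\Kos_{\dd_s}$, with a level structure and with a pole of order at most $\ell$ allowed at $x_0$. The points with no pole form an $H$-torsor over $\Kos_{\dd_s}$.

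Combine the action of $\mathbb G_m$ with the weight $2$ scaling of covectors. The resulting action preserves $L$. At the split bundle, its weights on $T_{Z/S}$ are positive. Its weights on the conormal space $H^1(X,(\fg/\fn)(-\ell x_0))^*$ are at least $2$. So $\cO(L)$ is a positively graded polynomial algebra over $\cO(S)$.

By Kostant's theorem, $H$ acts freely on $L$. Choose a graded linear complement $L_0$ to the $H$-orbits along the fixed section. As in \cite{GG}, the graded Nakayama lemma gives
\begin{equation}\label{slice}
H\times L_0\xrightarrow{\ \sim\ }L .
\end{equation}

\subsection{The global complex.}
For $\cF\in\D_\kappa(U)$, let $C(\cF)$ be the complex of global sections of the de Rham complex of $Z/S$, with coefficients in the derived pullback of $\cF[\hbar^{\pm1}]$ and with differential $\hbar\nabla-d\psi$. We place top forms in degree $0$. This functor has finite amplitude and commutes with colimits.

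Rescaling $\psi$ does not change the coefficient, since it is achieved by an automorphism of $\cP_T$. So the fiber of $C(\cF)$ at a field-valued point $(s,\hbar)$ is a shift of $\coeff_{\dd_s}(\cF)$.

Let $M$ be a coherent module on $U$. Choose a good filtration on $U$, and let $M_\hbar$ be the Rees module of its pullback to $Y$. It is a module over the Rees algebra $\cD_\hbar$, and we give $\hbar$ degree $2$. By \cite{Th}, it has a left resolution by modules $\cD_\hbar\otimes E_i$, where the $E_i$ are $H\rtimes\mathbb G_m$-equivariant vector bundles.

Apply the de Rham complex above to $\cD_\hbar\otimes E_i$, without inverting $\hbar$. For the order filtration, its associated graded is the Koszul complex of the conormal bundle. So its only cohomology is a module $Q_i$ in degree $0$. This module is $\hbar$-torsion-free, its grading is bounded below, and $Q_i/\hbar=\Gamma(L,E_i)$. We have $C(M)\cong Q_\bullet[\hbar^{-1}]$.

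\begin{lm}\label{global}
\begin{enumerate}
\item If $L$ does not meet $\SSp(M)$, then $C(M)=0$.
\item $C(M)$ lies in degrees $\le-d$, and $H^{-d}C(M)\cong H^0(Q_\bullet^{\fh})[\hbar^{-1}]$. Moreover, $Q_i^\fh/\hbar=\Gamma(L_0,E_i)$.
\end{enumerate}
\end{lm}

\begin{proof}
The complex $Q_\bullet/\hbar$ computes the derived restriction of $\gr M$ to $L$. So (1) follows from the graded Nakayama lemma.

By (\ref{slice}), $\Gamma(L,E_i)$ has no higher $\fh$-cohomology, and its invariants are $\Gamma(L_0,E_i)$. By the graded Nakayama lemma, $Q_i$ has no higher $\fh$-cohomology either, and $Q_i^\fh/\hbar$ is as stated. So $C^\bullet(\fh,Q_\bullet)\simeq Q_\bullet^\fh$ lies in degrees $\le0$.

On a weakly equivariant D-module, the difference between the derivative of the $H$-action and the action through $\fh\to\cD$ is D-linear. By Cartan's formula, it induces the given action on $Q_\bullet[\hbar^{-1}]$. It vanishes on $M$, so $\fh$ acts trivially on the cohomology of $C(M)$.

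Since $\fh$ is nilpotent of dimension $d$, the top cohomology of $C(M)$ reappears as the top cohomology of $C^\bullet(\fh,C(M))$, exactly $d$ degrees higher. This gives (2).
\end{proof}

\subsection{A formal lemma.}
By a completed Weyl algebra we mean a power series algebra in $\hbar$ and in pairs of variables with commutator $\hbar$. The next lemma is a formal version of the non-characteristic theorem of \cite{SKK}.

\begin{lm}\label{skk}
Let $R$ be a completed Weyl algebra with maximal ideal $\mathfrak m$, and let $\cE=R[[p,q]]$ with $[p,q]=\hbar$. Let $V$ be a finitely generated $\hbar$-torsion-free $\cE$-module such that $V/(\mathfrak mV+pV)$ is finite-dimensional. Then $p$ is injective on $V$, and $V/pV$ is finitely generated over $R$. If $V\ne0$, then $V/pV$ is not $\hbar$-torsion.
\end{lm}

\begin{proof}
By completeness, $V$ is finitely generated over the noetherian ring $R[[p]]$. So every $v\in V$ satisfies a relation $q^lv=\sum_{i<l}r_iq^iv$ with $r_i\in R[[p]]$. If $pv=0$, applying $p^l$ gives $l!\,\hbar^lv=0$. Hence $p$ is injective.

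By Gabber's theorem \cite[Theorem II]{Ga}, applied to $V/\hbar^2$, each minimal prime of the support of $V/\hbar$ is closed under the Poisson bracket. Such a prime contains a monic polynomial in $q$. If it also contained $p$, it would be stable under $\partial/\partial q$, which is impossible.

Let $V\neq0$, and localize at a generic point of the support of $V/(\hbar,p)$ over $R/\hbar$. There the length of the cokernel of $p$ on $V/\hbar$, minus the length of its kernel, is a positive multiplicity. This cokernel and kernel are the cokernel and kernel of $\hbar$ on $V/pV$. If $V/pV$ were $\hbar$-torsion, their lengths would be equal.
\end{proof}

\subsection{One isolated point suffices.}

\begin{thm}\label{nonvanishing}
Let $\cF\in\D_\kappa(U)$, and let $\zeta\in L$ lie over $\SSp(\cF)$. Suppose that, for every coherent piece $M$ of $\cF$, the points of $\sigma^{-1}(\sigma(\zeta))$ over $\SSp(M)$ lie in the orbit $H\zeta$ in a neighborhood of $\zeta$. Then $C(\cF)\ne0$.
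\end{thm}

\begin{proof}
\emph{Step 1: the microlocal complex.} Write $\zeta=(z,\xi)$. Near $z$, choose \'etale coordinates $(u,z_i,y_j)$ on $Y\times S$, such that $u$ are coordinates on $S$ and $Z=\{y=0\}$. Extend $\psi$ and the trivialization of the twisting off $Z$. Let $\cE$ be the completion of the Rees algebra of $Y\times S$ at the covector $(\xi,0)$. It is flat over that Rees algebra.

Replace each $\hbar\partial$ by $\hbar\partial-\partial\psi$, and subtract constants so that all generators vanish at our covector. This identifies $\cE$ with a completed Weyl algebra
\[
\cE=R[[p_1,q_1,\dots,p_e,q_e]],\qquad R=k[[u,v,\hbar]],\qquad e=\dim Y .
\]
Here the $p$'s are the $-y_j$ and the $\hbar\partial_{z_i}-\partial_{z_i}\psi$. They cut out $L$ inside $T^*Y\times S$. On $L$, the functions $(u,v)$ are the components of $\sigma$, and the $q$'s are coordinates along the fibers of $L\to S$. We reorder so that $q_1,\dots,q_d$ are local coordinates on $H\zeta$.

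Let $\wh C(\cF)$ be the Koszul complex of $p_1,\dots,p_e$ acting on $\cE[\hbar^{-1}]\otimes_\cD(\cF\boxtimes\cO_S)$, with top degree $0$. Near $z$, the complex $C(\cF)$ is the same Koszul complex before completion. So there is a natural transformation $C\to\wh C$.

\emph{Step 2: for a coherent subquotient $M$ of the cohomology of $\cF$, the complex $\wh C(M)$ lies in degrees $\ge-d$. If $\xi\in\SSp(M)$, then $H^{-d}\wh C(M)\neq0$.}

Let $V$ be the completion of $M_\hbar\boxtimes\cO_S$. By hypothesis, the support of $V/\hbar$ meets $\{p=u=v=q_1=\dots=q_d=0\}$ only in the closed point. So we may apply Lemma \ref{skk} to $p_e,\dots,p_{d+1}$ in turn, dividing by the $\hbar$-torsion each time.

We obtain a finitely generated $\hbar$-torsion-free module $V'$ over $R[[p_1,q_1,\dots,p_d,q_d]]$, which is non-zero if $\xi\in\SSp(M)$. The complex $\wh C(M)$ is the Koszul complex of $p_1,\dots,p_d$ on $V'[\hbar^{-1}]$. This gives the bound.

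The components of the moment map of $H$ annihilate $\gr M$, because the filtration is $H$-stable. They lie in the ideal $(p_1,\dots,p_e)$. The $d\times d$ matrix of their coefficients at $p_1,\dots,p_d$ is invertible, by our choice of $q_1,\dots,q_d$. So $p_iV'\subset\hbar V'$ for $i\le d$.

The operators $\nabla_i=p_i/\hbar$ on $V'$ commute and satisfy $[\nabla_i,q_j]=\delta_{ij}$. For $w\in V'$, the series $\sum_\alpha(-q)^\alpha\nabla^\alpha w/\alpha!$ converges. Its sum is killed by all $\nabla_i$ and is congruent to $w$ modulo the maximal ideal. So $H^{-d}\wh C(M)\ne0$ when $V'\ne0$.

\emph{Step 3: the image of $H^{-d}C(M)$ generates $H^{-d}\wh C(M)$ over $R[\hbar^{-1}]$.}

Define $\wh Q_i$ from $\cD_\hbar\otimes E_i$ by the Koszul complex of Step 1, without inverting $\hbar$. It is $\hbar$-adically complete and $\hbar$-torsion-free, and $\wh Q_i/\hbar$ is the completion of $\Gamma(L,E_i)$ at $\zeta$. The action of $\fh$ extends to it by continuity and commutes with $R$.

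By (\ref{slice}) and the formal Poincar\'e lemma, $\wh Q_i$ has no higher $\fh$-cohomology, and $\wh Q_i^\fh/\hbar$ is the completion of $\Gamma(L_0,E_i)$. The proof of Lemma \ref{global}(2) now gives
\[
H^{-d}\wh C(M)\cong H^0(\wh Q_\bullet^\fh)[\hbar^{-1}],
\]
compatibly with the map from $H^{-d}C(M)$.

The module $H^0(\wh Q_\bullet^\fh)/\hbar$ is the completion of $\gr M|_{L_0}$. By hypothesis, its support is quasi-finite over $T^*S$. So it is generated over $R/\hbar$ by finitely many elements of $\Gamma(L_0,E_0)$. Lift them to elements $w_1,\dots,w_l\in Q_0^\fh$. The resulting map $R^l\oplus\wh Q_1^\fh\to\wh Q_0^\fh$ is surjective modulo $\hbar$, and hence surjective. This proves the claim.

\emph{Step 4.} Shift $\cF$ so that $\xi\in\SSp(M)$ for a coherent $M\subset H^0(\cF)$. By Steps 2 and 3, some class in $H^{-d}C(M)$ has non-zero image in $H^{-d}\wh C(M)$.

The bounds of Lemma \ref{global}(2) and Step 2 pass to filtered colimits. By finite amplitude, they also pass to unbounded complexes. The upper bound gives $H^{-d}C(\tau^{\le0}\cF)\cong H^{-d}C(H^0\cF)$, so our class lifts to $H^{-d}C(\tau^{\le0}\cF)$. The lower bound shows that both maps
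\[
H^{-d}\wh C(M)\to H^{-d}\wh C(H^0\cF),\qquad H^{-d}\wh C(\tau^{\le0}\cF)\to H^{-d}\wh C(\cF)
\]
are injective. So the lift has non-zero image in $H^{-d}\wh C(\cF)$. That map factors through $H^{-d}C(\cF)$.
\end{proof}

\section{Conservativity of Whittaker coefficients.}

\subsection{Coefficients and singular support.}

\begin{pr}\label{main}
Let $\cF\in\D_\kappa(\Bun_G)$.
\begin{enumerate}
\item If $\dd$ is a datum over $K$ and $\SSp(\cF)$ does not meet $\Kos_\dd$, then $\coeff_\dd(\cF)=0$.
\item Let $X^\circ$ and $\dd_0$ be as in Section \ref{kos}. If $\SSp(\cF)$ meets $\Kos_{\dd_0}$, then $\coeff_{\dd_0(-D)}(\cF)\neq0$ for some $D$ supported on $X^\circ_K$, for some $K$.
\end{enumerate}
\end{pr}

\begin{proof}
For (1), apply Lemma \ref{global}(1) over $K$, with $S=\on{Spec}K$, to the coherent pieces of $\cF$.

For (2), take $z$ and $y_1,\dots,y_m$ from Proposition \ref{isolated}. Let the points $y_j$ of the divisor of $z$ move, keeping their coweights. This gives a family of data over an affine neighborhood $S$ of $(y_j)$ in $(X^\circ)^m$. Form the chart of Section \ref{charts}, with $x_0$ different from the $y_j$, and lift $z$ to $\zeta\in L$.

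By Lemma \ref{momentum}(2), the components of $\sigma$ on the Kostant slice through $z$ are the $\pm\sm_{y_j}$. So Proposition \ref{isolated} verifies the hypothesis of Theorem \ref{nonvanishing}. Hence $C(\cF)\neq0$, and one of its fibers is non-zero.
\end{proof}

\begin{rem}
If $\SSp(\cF)$ is nilpotent, one can take $m=0$. Then $D$ is defined over $k$, as in \cite{Bo1}.
\end{rem}

\begin{proof}[Proof of Theorem \ref{B}]
If $\SSp(\cF)$ meets some $\Kos_D$, apply Proposition \ref{main}(2) with $X^\circ=X$. If it meets none over $k$, then by spreading out it meets none over any $K$, and Proposition \ref{main}(1) applies.
\end{proof}

\subsection{Tempered objects.}

\begin{proof}[Proof of Theorem \ref{C}]
By Section \ref{generic}, the $\Kos_\dd$ cover exactly the generically regular locus. So Proposition \ref{main} gives the equivalence of (a) and (b). If the center is connected, all classes $[\varphi]$ are trivial, so the $\Kos_D$ already cover this locus. Then Theorem \ref{B} gives the last assertion. Proposition \ref{localform} shows that (b) implies (c).

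Assume (c). Put $N_1=\Ad_{t^{-\check\rho}}L^+N$. For $\varpi=0$ we have $I_\varpi/(I_\varpi\cap L^+G)=N_1/L^+N$. So the $(N_1,\chi)$-average of $\cF$ vanishes.

Let $\dd$ be non-degenerate at $x$, and let $\mathcal Z$ be $\Bun_N^\dd$ with full level structure at $x$. The group $N_1$ acts on $\mathcal Z$ by regluing. For a suitable trivialization of $\cP_T$ near $x$, the function $\psi$ transforms by $\chi$. Integrating first along $\mathcal Z/L^+N\to\mathcal Z/N_1$, we get $\coeff_\dd(\cF)=0$. By Proposition \ref{main}(2) with $X^\circ=X\setminus\{x\}$, the set $\SSp(\cF)$ meets no $\Kos_\dd$ with $\dd$ non-degenerate at $x$.

Suppose that (b) fails. By Proposition \ref{free}, $\SSp(\cF)$ contains a Higgs bundle that is regular at $x$. The generic $B$-reductions that put it in a Kostant slice are the $k(X)$-points of a trivial torsor under the connected group $J/Z_G$. Over the formal disc at $x$ there is such a reduction that is non-degenerate. Connected linear groups over $k(X)$ satisfy weak approximation \cite{CTG}. So there is a global reduction that is non-degenerate at $x$, a contradiction.
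\end{proof}

\subsection{Cuspidal objects.}

\begin{proof}[Proof of Theorem \ref{A}]
Choose distinct points $x_l$ and dominant coweights $\varpi_l$ of $G_{\ad}$ that generate $\Gamma$, with $m\geq1$. By Proposition \ref{cusp}, $\Av_\varpi(\cF)\ne0$. By Propositions \ref{localform} and \ref{standard}, $\SSp(\cF)$ meets some $\Kos_D$. By Theorem \ref{B}, $\coeff^{\loc}(\cF)\ne0$.
\end{proof}

\begin{thebibliography}{AGKRRV}
\bibitem[AGKRRV]{AGKRRV} D.~Arinkin, D.~Gaitsgory, D.~Kazhdan, S.~Raskin, N.~Rozenblyum, Y.~Varshavsky, \emph{The stack of local systems with restricted variation and geometric Langlands theory with nilpotent singular support}, arXiv:2010.01906.
\bibitem[Be]{Be} D.~Beraldo, \emph{On the geometric Ramanujan conjecture}, arXiv preprint (2021).
\bibitem[Bj]{Bj} J.-E.~Bj\"ork, \emph{Analytic D-modules and applications}, Kluwer, 1993.
\bibitem[Bo1]{Bo1} E.~Bogdanova, \emph{Non-vanishing of quantum geometric Whittaker coefficients}, arXiv:2508.19058.
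\bibitem[Bo2]{Bo2} E.~Bogdanova, \emph{Quantum Betti geometric Langlands functor}, arXiv:2606.29585.
\bibitem[CTG]{CTG} J.-L.~Colliot-Th\'el\`ene, P.~Gille, \emph{Remarques sur l'approximation faible sur un corps de fonctions d'une variable}, Progr. Math. 226 (2004).
\bibitem[CTS]{CTS} J.-L.~Colliot-Th\'el\`ene, J.-J.~Sansuc, \emph{Fibr\'es quadratiques et composantes connexes r\'eelles}, Math. Ann. 244 (1979).
\bibitem[DG1]{DG1} V.~Drinfeld, D.~Gaitsgory, \emph{On some finiteness questions for algebraic stacks}, Geom. Funct. Anal. 23 (2013).
\bibitem[DG2]{DG2} V.~Drinfeld, D.~Gaitsgory, \emph{Geometric constant term functor(s)}, Selecta Math. 22 (2016).
\bibitem[EF]{EF} D.~Eisenbud, E.~Frenkel, appendix to M.~Musta\c t\u a, \emph{Jet schemes of locally complete intersection canonical singularities}, Invent. Math. 145 (2001).
\bibitem[FR]{FR} J.~F{\ae}rgeman, S.~Raskin, \emph{Non-vanishing of geometric Whittaker coefficients for reductive groups}, arXiv:2207.02955.
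\bibitem[Ga]{Ga} O.~Gabber, \emph{The integrability of the characteristic variety}, Amer. J. Math. 103 (1981).
\bibitem[GG]{GG} W.~L.~Gan, V.~Ginzburg, \emph{Quantization of Slodowy slices}, Int. Math. Res. Not. (2002).
\bibitem[GL]{GL} D.~Gaitsgory, S.~Lysenko, \emph{Parameters and duality for the metaplectic geometric Langlands theory}, Selecta Math. 24 (2018).
\bibitem[HPS]{HPS} R.~Howe, I.~Piatetski-Shapiro, \emph{A counterexample to the ``generalized Ramanujan conjecture'' for (quasi-)split groups}, Proc. Sympos. Pure Math. 33 (1979).
\bibitem[Ko]{Ko} B.~Kostant, \emph{On Whittaker vectors and representation theory}, Invent. Math. 48 (1978).
\bibitem[Ly]{Ly} S.~Lysenko, \emph{Moduli of metaplectic bundles on curves and theta-sheaves}, arXiv:math/0405021.
\bibitem[NT]{NT} D.~Nadler, J.~Taylor, \emph{The Whittaker functional is a shifted microstalk}, arXiv preprint (2022).
\bibitem[NY]{NY} D.~Nadler, Z.~Yun, \emph{Spectral action in Betti geometric Langlands}, arXiv:1611.04078.
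\bibitem[OAI]{OAI} OpenAI, \emph{Global quantum geometric Langlands at irrational level}, preprint (October 2026), github.com/openai/math.
\bibitem[Pa]{Pa} J.~Park, \emph{Spectral action in Betti metaplectic Langlands}, arXiv:2611.19626.
\bibitem[Ra]{Ra} S.~Raskin, \emph{W-algebras and Whittaker categories}, Selecta Math. 27 (2021).
\bibitem[SKK]{SKK} M.~Sato, T.~Kawai, M.~Kashiwara, \emph{Microfunctions and pseudo-differential equations}, Lecture Notes in Math. 287 (1973).
\bibitem[Ta]{Ta} J.~Taylor, \emph{The tilting property of Whittaker averaged central sheaves}, arXiv:2606.25387.
\bibitem[Th]{Th} R.~Thomason, \emph{Equivariant resolution, linearization, and Hilbert's fourteenth problem over arbitrary base schemes}, Adv. Math. 65 (1987).
\bibitem[Va]{Va} Y.~Varshavsky, \emph{Moduli spaces of principal $F$-bundles}, Selecta Math. 10 (2004).
\end{thebibliography}

\end{document}
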